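# Zeros of high derivatives of complex polynomials with an arbitrary root distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_n$ have $n$ independent roots with a common law $\mu$ on $\mathbb C$. Hoskins and Kabluchko conjectured that the zeros of the $\lfloor tn\rfloor$-th derivative of $P_n$ have a deterministic limiting distribution. We prove this for every $\mu$, with almost sure convergence, and identify the limit by a minimax formula. We also prove that *every* sequence of polynomials with limiting root distribution $\mu$ has this same limit, provided $\mu$ is singular with respect to arclength on each rectifiable curve. This covers all measures with a density, and hence characteristic polynomials of i.i.d. random matrices.

## 1. Introduction

For a nonzero polynomial $Q$ put $Z_n(Q)=\frac1n\sum_{Q(x)=0}\delta_x$, counting multiplicities. Convergence of measures means weak convergence. Throughout, $\mu$ is a Borel probability measure on $\mathbb C$, and $k_n$ are integers with $k_n/n\to t\in(0,1)$.

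Let $P_n$ have i.i.d. roots $X_1,\dots,X_n$ with law $\mu$. Following Steinerberger and O'Rourke–Steinerberger [OS], Hoskins and Kabluchko [HK, §1.1] conjectured that for any $\mu$ the measures $Z_n(P_n^{(\lfloor tn\rfloor)})$ converge in probability to a deterministic measure of mass $1-t$.

### Previous results

- **Few derivatives.** One derivative preserves the limit $\mu$ (Kabluchko [K]). So do $o(n)$ derivatives (Zhu [Z]).
- **Real roots.** The limit is a rescaled free additive convolution power of $\mu$ [HK, AGP].
- **Rotationally invariant $\mu$.** O'Rourke [O] proved convergence in probability when $\int\log(1+|x|)\,d\mu<\infty$. Jalowy [J] proved almost sure convergence when $\int|\log|x||^{2+\delta}d\mu<\infty$. He also treated some nonsymmetric measures, assuming uniqueness for a self-consistent equation.
- **Finitely supported $\mu$.** This case was analysed by Bøgvad–Hägg–Shapiro [BHS] and Hägg–Shapiro [HS], using saddle points.
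- **Other models with complex roots.** Limits are known for polynomials with independent coefficients [FY, HHJK1] and for structured configurations on concentric circles [NV, HP]. For general deterministic sequences, the Cauchy transform is controlled in an exterior region [MR], which does not determine the limit measure.

O'Rourke [O] explicitly leaves open the removal of rotational invariance, the removal of the moment condition, and the case of characteristic polynomials of random matrices.

### New results

For a finite positive measure $\sigma$ of total mass $|\sigma|$, set
$$\ell_x(w)=\frac{w-x}{1+|x|},\qquad U_\sigma(w)=\int\log|\ell_x(w)|\,d\sigma(x).$$
This normalization needs no moment assumption. The function $U_\sigma$ is subharmonic, $\Delta U_\sigma=2\pi\sigma$, and $U_\sigma(w)\le|\sigma|\log^+|w|$.

A *loop around $z$* is a piecewise smooth Jordan curve with $z$ in its interior. For $0<s<|\sigma|$ define
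$$V_{\sigma,s}(z)=\inf_{\gamma\text{ loop around }z}\ \max_{w\in\gamma}\big(U_\sigma(w)-s\log|w-z|\big).\tag{1}$$
Up to an additive constant, this is the "barrier" of [HS] when $\sigma$ has finite support, and the function $v_t$ of [O] when $\sigma$ is rotationally invariant.

**Theorem 1.** *For every probability measure $\mu$ on $\mathbb C$, the function $V_{\mu,t}$ agrees almost everywhere with a subharmonic function, and*
$$\mu_t:=\tfrac1{2\pi}\Delta V_{\mu,t}$$
*has mass $1-t$. If $P_n$ has i.i.d. roots with law $\mu$, then $Z_n(P_n^{(k_n)})\to\mu_t$ almost surely.*

**Theorem 2.** *Suppose that, for every rectifiable curve $\Gamma$, the measure $\mu$ and arclength on $\Gamma$ are mutually singular. Then every sequence of polynomials with $\deg P_n=n$ and $Z_n(P_n)\to\mu$ satisfies $Z_n(P_n^{(k_n)})\to\mu_t$.*

The hypothesis holds for measures with a planar density, for atomic measures, and for their mixtures. It cannot be dropped. The zeros of the derivatives of $z^n-1$ are all at the origin, whereas $\mu_t$ has no atom when $\mu$ is uniform on the unit circle (§7). The same obstruction appears informally in the universality conjecture for the heat flow in [HHJK2], which excludes roots "too evenly spaced along a curve."

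**Corollary 3.** *Let $\mu$ be as in Theorem 2, and let $P_n$ be random polynomials of degree $n$ with $Z_n(P_n)\to\mu$ almost surely, or in probability. Then $Z_n(P_n^{(k_n)})\to\mu_t$ in the same sense.*

This follows by applying Theorem 2 to each realization, along almost surely convergent subsequences in the second case. By the circular law [TV], it applies to the characteristic polynomial of $n^{-1/2}M_n$ whenever $M_n$ has i.i.d. entries with a fixed law of mean $0$ and variance $1$.

### An analogy and an outline

Hasebe and Ueda [HU] showed that an $n$-th root limit, the free multiplicative law of large numbers, turns additive convolutions into max-convolutions. To a law $\lambda$ on $[0,\infty)$ they attach two laws $\Xi(\lambda)$ and $\Theta(\lambda)$. The first is given by
$$\Xi(\lambda)([0,r])=\int\frac r{r+x}\,d\lambda(x).$$
The quantile function of $\Theta(\lambda)$ is that of $\Xi(\lambda)$ divided by its argument. They prove that $\Theta$ carries free additive convolution powers to free max-convolution powers.

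For nonnegative roots, differentiation realizes the additive powers. In polynomial terms, their identity says that after taking $n$-th roots of coefficients, differentiation reduces to an explicit rescaling and the deletion of an initial part of the Newton polygon.

We take an analogous $n$-th root limit at every point $z\in\mathbb C$. Cauchy's integral for $P_n^{(k_n)}(z)$ then becomes a maximum over a contour, which gives (1) as an upper bound. For complex roots we must rule out further cancellation. There are three steps.

1. Cauchy's bound is always attained, on the exponential scale, after deleting one suitable root (§3).
2. If the bound is not attained by $P_n$ itself, the Taylor series of $P_n$ has a long gap (§4).
3. A gap forces a positive fraction of the roots to be special. Exchangeability makes this exponentially unlikely (§5). Deterministically, it forces part of $\mu$ onto a rectifiable curve (§6).

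The transform $\Xi$ of [HU] also appears in the estimates of §2. Section 7 makes the connection with max-convolution exact. Deleting a root is also the starting point of the different method in [J].

## 2. Potentials on loops

In all statements, $n$ may run through any infinite subset of $\mathbb N$. Write $[Q]_i$ for the coefficient of $w^i$ in $Q$, with $[Q]_i=0$ for $i<0$, and put $\|Q\|=\sum_i|[Q]_i|$. Call $Q$ *normalized* if it is a product of factors $\ell_x$. In that case
$$\|Q\|\le1,\qquad \tfrac1n\log|Q|=U_{Z_n(Q)}.$$

We use the following standard compactness theorem and Hartogs lemma [H, Theorem 4.1.9].

**(H)** A sequence of subharmonic functions $u_n$ on $\mathbb C$ that is locally uniformly bounded above has a subsequence converging either locally uniformly to $u\equiv-\infty$, or in $L^1_{\rm loc}$ to a subharmonic function $u$. Whenever such convergence holds,
$$\limsup_n\max_K(u_n-f)\le\max_K(u-f)$$
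for every compact $K$ and continuous $f$ on $K$.

For $r>0$ define
$$U^r_\sigma(a)=\int\log\frac{|a-x|+r}{1+|x|}\,d\sigma(x),\qquad \Xi_{\sigma,a}(r)=r\,\partial_rU_\sigma^r(a)=\int\frac{r\,d\sigma(x)}{r+|a-x|}.$$
Thus $\Xi_{\sigma,a}$ is the Hasebe–Ueda transform of the distribution of distances to $a$.

We have $U_\sigma^r\ge U_\sigma$, and $\|U^r_\sigma-U_\sigma\|_{L^1(K)}\le C_K|\sigma|r$ for compact $K$. The integrand defining $U^r_\sigma$ is bounded and continuous in $x$, and $1/r$-Lipschitz in $a$. Hence $\sigma_n\to\sigma$ implies that $U^r_{\sigma_n}\to U^r_\sigma$ locally uniformly, and that $U_{\sigma_n}\to U_\sigma$ in $L^1_{\rm loc}$.

The function $\Xi_{\sigma,a}$ increases from $\sigma(\{a\})$ to $|\sigma|$. Consequently,
$$\Xi_{\sigma,a}(r)\le\frac{U^1_\sigma(a)-U^r_\sigma(a)}{\log(1/r)}\qquad(0<r<1),\tag{2}$$
and, if $\sigma(\{a\})<s<|\sigma|$,
$$U^r_\sigma(a)-s\log r\to+\infty\quad\text{as }r\to0\text{ and as }r\to\infty.\tag{3}$$

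The next lemma is a version of the classical minimum modulus estimate.

**Lemma 4.** *If $I\subset(0,r]$ has Lebesgue measure at least $r/2$, there is $\rho\in I$ such that*
$$U_\sigma(w)\ge U^r_\sigma(a)-18\,\Xi_{\sigma,a}(r)\qquad\text{whenever }|w-a|=\rho.$$

*Proof.* Write $y=|x-a|$. On the circle $|w-a|=\rho\le r$,
$$U_\sigma^r(a)-U_\sigma(w)\le\int\log\frac{y+r}{|y-\rho|}\,d\sigma(x),$$
and the integrand is nonnegative. If $y\ge2r$, the integrand is at most $2r/(y-r)\le6r/(y+r)$. If $y<2r$, its integral over $\rho\in(0,r)$ is at most $r(1+\log6)\le 9r^2/(y+r)$. In both cases its average over $I$ is at most $18r/(y+r)$. Apply Tonelli's theorem. ∎

**Lemma 5.** *(a) Let $0<s<|\sigma|$, let $\gamma$ be a loop around $z$, let $a\in\gamma$, and put $r=|a-z|$. Then*
$$\max_{w\in\gamma}\big(U_\sigma(w)-s\log|w-z|\big)\ge U^r_\sigma(z)-s\log r-20|\sigma|.$$

*(b) Let $\sigma_n\to\sigma$. Let $\gamma_n$ be loops around $0$, and suppose that $a_n\in\gamma_n$ tend to $a\ne0$. Let $B_n$ be finite unions of discs whose radii have sum $o(1)$. Then, for large $n$, there are points $w_n\in\gamma_n\setminus B_n$ with*
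$$w_n\to a,\qquad\liminf_n U_{\sigma_n}(w_n)\ge U_\sigma(a).$$

*Proof.* (a) Every circle centred at $a$ of radius less than $r$ meets $\gamma$, since otherwise $\gamma$ could not surround $z$. Lemma 4 therefore gives $w\in\gamma$ with $|w-z|\le2r$ and $U_\sigma(w)\ge U^r_\sigma(a)-18|\sigma|$. Finally, $U^r_\sigma(a)\ge U^r_\sigma(z)-|\sigma|\log2$.

(b) Fix $r<\min(1,|a|)$ and put $e_r=18/\log(1/r)$. For large $n$, apply Lemma 4 at $a_n$, taking for $I$ the radii in $(0,r]$ whose circles miss $B_n$. Each of these circles meets $\gamma_n$. By (2), there is $w_n\in\gamma_n\setminus B_n$ with $|w_n-a_n|\le r$ and
$$U_{\sigma_n}(w_n)\ge(1+e_r)U^r_{\sigma_n}(a_n)-e_rU^1_{\sigma_n}(a_n).$$
The right side has a limit that is at least $(1+e_r)U_\sigma(a)-e_rU^1_\sigma(a)$. Now let $r$ tend to $0$ sufficiently slowly with $n$. ∎

Suppose $\sigma(\{z\})<s<|\sigma|$. By (3) and Lemma 5(a), $V_{\sigma,s}(z)$ is finite, and every minimizing sequence of loops in (1) stays in a compact subset of $\mathbb C\setminus\{z\}$. The function $V_{\sigma,s}$ is also upper semicontinuous: translating loops to the origin exhibits it as an infimum of upper semicontinuous functions.

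## 3. Cauchy's bound is attained after deleting one root

Let $T_mQ=\sum_{i\le m}[Q]_iw^i$.

**Lemma 6.** *Let $Q$ have roots $x_1,\dots,x_N$, and put $Q_j=Q/(w-x_j)$. For $m\ge1$,*
$$\Big(\frac{T_mQ}{Q}\Big)'(w)=\frac{w^m}{Q(w)}\sum_{j=1}^N\frac{x_j[Q_j]_m}{w-x_j}.$$

*Proof.* Truncating the identities $Q=(w-x_j)Q_j$ and $Q'=\sum_jQ_j$ gives
$$T_mQ=(w-x_j)T_{m-1}Q_j-x_j[Q_j]_mw^m,\qquad (T_mQ)'=\sum_jT_{m-1}Q_j.$$
Substitute these into $Q\cdot(T_mQ/Q)'=(T_mQ)'-\sum_jT_mQ/(w-x_j)$. ∎

**Proposition 7.** *Let $Q_n$ be normalized polynomials with $Z_n(Q_n)\to\sigma$. Suppose $m_n/n\to s$, where $\sigma(\{0\})<s<|\sigma|$. Then*
$$\liminf_n\frac1n\log\max_{x:\,Q_n(x)=0}\big|[Q_n/\ell_x]_{m_n}\big|\ge V_{\sigma,s}(0).$$

*Proof.* Write $Q=Q_n$, $m=m_n$, $V=V_{\sigma,s}(0)$ and $\chi=T_mQ/Q$. The degree of $Q$ is $O(n)$. Suppose that along a subsequence the maximum is at most $e^{nc}$, with $c<V$. Since $|x_j[Q_j]_m|\le|[Q/\ell_{x_j}]_m|$, Lemma 6 gives
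$$|\chi'(w)|\le e^{nc}\,\frac{|w|^m}{|Q(w)|}\sum_j\frac1{|w-x_j|}.\tag{4}$$

*Step 1: two circles.* Fix $r>0$. By Lemma 4, there is a circle centred at $0$, with radius in $[r/2,r]$, on which
$$\tfrac1n\log|Q(w)/w^m|\ge U^r_\sigma(0)-s\log r-18|\sigma|-o(1).$$
By (3), we can fix a small $r_0<1$ and a large $r_1>2$ for which the right side eventually exceeds $1$.

Since $\|Q\|\le1$, we have $|Q-T_mQ|\le|w|^m$ for $|w|\le1$, and $|T_mQ|\le|w|^m$ for $|w|\ge1$. So the fixed annulus $A=\{r_0/2\le|w|\le r_1\}$ contains two circles centred at $0$ such that
$$|\chi-1|\le e^{-n}\ \text{ on the inner circle},\qquad|\chi|\le e^{-n}\ \text{ on the outer circle}.$$

*Step 2: a level curve.* Fix $c'\in(c,V)$. Let $B_n$ be the union of the open discs of radius $n^{-2}$ about the roots of $Q$. Call a point $w\in A\setminus B_n$ *high* if $|Q(w)/w^m|\ge e^{nc'}$.

Within distance $n^{-4}$ of a high point, the logarithmic derivative of $Q/w^m$ is $O(n^3)$. Thus $|Q/w^m|\ge\frac12e^{nc'}$ there, and (4) gives $|\chi'|=O(n^3e^{-n(c'-c)})$. The high points can be covered by $O(n^8)$ discs of radius $n^{-4}$ centred at high points. Hence the values of $|\chi|$ at high points form a set of Lebesgue measure $o(1)$.

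Choose $y\in(1/3,2/3)$ outside this set and different from the modulus of every critical value of the nonconstant rational function $\chi$. Between the two circles, the set $\{|\chi|=y\}$ is a finite union of disjoint smooth Jordan curves. It separates the two circles, so one of these curves is a loop $\gamma_n$ around $0$. By construction, $\gamma_n\subset A$ contains no high point.

*Step 3: contradiction.* By (1), some $a_n\in\gamma_n$ satisfies $U_\sigma(a_n)-s\log|a_n|\ge V$. Pass to a subsequence with $a_n\to a\in A$. Upper semicontinuity gives $U_\sigma(a)-s\log|a|\ge V$. Lemma 5(b) now provides $w_n\in\gamma_n\setminus B_n$ with
$$\liminf_n\tfrac1n\log|Q(w_n)/w_n^m|\ge V>c'.$$
These points are high for large $n$, a contradiction. ∎

Let $\beta$ be the bounded Lipschitz distance between finite measures, defined by $1$-Lipschitz test functions bounded by $1$. It metrizes weak convergence. Adding $d$ roots to $Q$ moves $Z_n(Q)$ by at most $d/n$ in this distance.

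**Corollary 8.** *Suppose $\mu(\{0\})<t$ and $c<V_{\mu,t}(0)$. There is $\delta>0$ with the following property. If $n\ge1/\delta$, $|m/n-t|\le\delta$, and $Q$ is normalized with $\beta(Z_n(Q),\mu)\le\delta$, then*
$$|[Q/\ell_x]_m|>e^{nc}\quad\text{for some root }x\text{ of }Q.$$

*Proof.* Counterexamples with $\delta\to0$ would contradict Proposition 7. ∎

## 4. Reduction to gaps

From now on $P_n$ is normalized, has degree $n$, and satisfies $Z_n(P_n)\to\mu$. Put $V=V_{\mu,t}$. The following notion is modelled on Ostrowski's gaps in power series.

**Definition.** The sequence $(P_n)$ has a *gap at $z$* if there are $c<V(z)$ and $\eta>0$ such that, for infinitely many $n$,
$$|P_n^{(i)}(z)/i!|\le e^{nc}\qquad\text{for all }k_n\le i\le k_n+\eta n.\tag{5}$$

This notion is translation invariant. Indeed, the normalized polynomial with roots $x_j-z$ is
$$P_n(z+w)\prod_j\frac{1+|x_j|}{1+|x_j-z|}=e^{n(\kappa+o(1))}P_n(z+w),\qquad\kappa=\int\log\frac{1+|x|}{1+|x-z|}\,d\mu(x),$$
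and translating $\mu$ adds the same constant $\kappa$ to the value of (1). To study a gap at a given point, we may therefore move that point to $0$.

**Proposition 9.** *Suppose that for almost every $z$ there is no gap at $z$. Then $V$ agrees almost everywhere with a subharmonic function, $\mu_t$ has mass $1-t$, and $Z_n(P_n^{(k_n)})\to\mu_t$.*

*Proof.* Put $u_n=\frac1n\log|P_n^{(k_n)}/k_n!|$. Cauchy's formula on unit circles gives $u_n(z)\le\log(1+|z|)$. Cauchy's formula on an arbitrary fixed loop, together with (H), gives $\limsup_n u_n(z)\le V(z)$. Thus every subsequential limit $u$, in the sense of (H), satisfies $u\le V$ almost everywhere.

Suppose $u(z)<c_0<c<V(z)$. By upper semicontinuity and (H), there is $\rho\in(0,1)$ such that $u_n\le c_0$ on $\overline D(z,\rho)$ for all large $n$ in the subsequence. We have
$$\frac{P_n^{(k)}(z+w)}{k!}=\sum_{i\ge0}\binom{k+i}{k}\frac{P_n^{(k+i)}(z)}{(k+i)!}\,w^i.$$
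Cauchy's inequality therefore gives
$$|P_n^{(k_n+i)}(z)|/(k_n+i)!\le e^{nc_0}\rho^{-i}.$$
This is a gap at $z$, with $\eta=(c-c_0)/\log(1/\rho)$.

Hence $u=V$ almost everywhere. As $V$ is finite off a finite set, $u\not\equiv-\infty$. So $u_n\to V$ in $L^1_{\rm loc}$. Taking Laplacians shows that $Z_n(P_n^{(k_n)})\to\mu_t$ vaguely and that $|\mu_t|\le1-t$.

It remains to show that no mass escapes. Choose $L\ge1$ with $p=\mu(\{|x|\le L\})>t$, and let $\mu'$ be the restriction of $\mu$ to $\{|x|>L\}$. For $|z|\ge2L$ and $|x|\le L$, we have $|z-x|+r\ge(|z|+r)/2$. So Lemma 5(a) gives
$$V(z)\ge(p-t)\log|z|+U_{\mu'}(z)-C_L\qquad(|z|\ge2L).$$
The circular means of $U_{\mu'}$ are finite and nondecreasing. Hence the mean of $u$ on $|z|=R$ is at least $(p-t)\log R-O(1)$ for almost every large $R$. Jensen's formula gives $|\mu_t|\ge p-t$. Letting $L\to\infty$, we obtain $|\mu_t|=1-t$, and so the convergence is weak. ∎

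## 5. Proof of Theorem 1

Let $X_1,X_2,\dots$ be i.i.d. with law $\mu$, and put $P_n=\prod_{j\le n}\ell_{X_j}$. Almost surely $Z_n(P_n)\to\mu$.

The parameters in (5) may be taken rational, so the existence of a gap at $z$ is jointly measurable in $z$ and the sample. By Fubini's theorem and Proposition 9, it suffices to prove that a gap at a fixed $z$ with $\mu(\{z\})<t$ has probability zero. Move $z$ to $0$, and fix $c<V(0)$ and $\eta>0$.

Take $\delta$ from Corollary 8 and set
$$d=\lfloor n\min(\delta,\eta)/4\rfloor,\qquad m=k_n+2d.$$
Define the *depth* of a polynomial by
$$\operatorname{dp}(Q)=\sup\{g\in\mathbb Z_{\ge0}:\ |[Q]_i|\le e^{nc}\text{ for all }m-g<i\le m\}.$$
Since $|[Q\ell_x]_i|\le\max(|[Q]_i|,|[Q]_{i-1}|)$, we have
$$\operatorname{dp}(Q\ell_x)\ge\operatorname{dp}(Q)-1.\tag{6}$$

Let $E_n$ be the event that $\operatorname{dp}(P_n)\ge2d$ and $\beta(Z_n(P_n),\mu)\le\delta/2$. Condition (5) implies the first requirement, and the second holds almost surely for all large $n$. By Borel–Cantelli, it suffices to show that $\sum_n\mathbb P(E_n)<\infty$.

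Add $d$ further roots, and define
$$Q=P_{n+d},\qquad S=\{j\le n+d:\ \operatorname{dp}(Q/\ell_{X_j})<d\}.$$

**Claim.** *For large $n$, on $E_n$ we have $S\subset\{1,\dots,n\}$ and $|S|\ge d$.*

If $j>n$, then $Q/\ell_{X_j}$ is $P_n$ times $d-1$ factors. Its depth exceeds $d$ by (6), so $j\notin S$. Likewise $\operatorname{dp}(Q)\ge d$.

Suppose $|S|<d$, and put $R=\prod_{j\in S}\ell_{X_j}$. The polynomial $QR$ has at most $2d\le\delta n/2$ more roots than $P_n$, and each of its roots is one of $X_1,\dots,X_{n+d}$. By Corollary 8, there is $j\le n+d$ with $\operatorname{dp}(QR/\ell_{X_j})=0$. However, (6) gives the following.

- If $j\in S$, the depth of $Q\cdot(R/\ell_{X_j})$ is at least $d-|S|+1>0$.
- If $j\notin S$, the depth of $(Q/\ell_{X_j})\cdot R$ is at least $d-|S|>0$.

This contradiction proves the claim.

The definition of $S$ is equivariant under permutations of $X_1,\dots,X_{n+d}$. Hence, conditionally on its size, $S$ is a uniformly distributed subset of $\{1,\dots,n+d\}$. For large $n$ it follows that
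$$\mathbb P(E_n)\le\mathbb P\big(|S|\ge d,\ S\subset\{1,\dots,n\}\big)\le\Big(\frac n{n+d}\Big)^{d}.$$
This is exponentially small in $n$, which proves Theorem 1. ∎

## 6. Proof of Theorem 2

We use two published results. Here $\mathcal H^1$ denotes one-dimensional Hausdorff measure.

**(D)** [M, Theorem 2.12]. Let $\nu,\omega$ be Radon measures on $\mathbb C$. If
$$\liminf_{\rho\to0}\frac{\nu(\overline D(a,\rho))}{\omega(\overline D(a,\rho))}<\infty\quad\text{for $\nu$-almost every }a,$$
then $\nu\ll\omega$.

**(B)** (Bishop [B], extending [BCGJ]). Suppose the harmonic measures of two disjoint planar domains are mutually absolutely continuous on a Borel set $E$. Then $E$ has a subset of full harmonic measure that is covered by countably many rectifiable curves, and on which both harmonic measures are absolutely continuous with respect to $\mathcal H^1$.

The main step holds for every $\mu$.

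**Proposition 10.** *Suppose $(P_n)$ has a gap at a point $z$ with $\mu(\{z\})<t$. Then there is a nonzero measure $\nu\le\mu$ that is absolutely continuous with respect to the harmonic measures of each of two disjoint simply connected domains in the Riemann sphere.*

*Proof.* Move $z$ to $0$, and restrict to the $n$ satisfying (5). Write $P=P_n$. All estimates below are for large $n$.

Fix $c_1\in(c,V(0))$, and take $\delta$ from Corollary 8 for the threshold $c_1$. Decrease $\eta$ so that $\eta<\min(\delta,t,1-t)$. Choose first $L\ge2$ and then $\varepsilon\in(0,\eta/6)$ such that
$$L^{-\eta/6}\le e^c,\qquad\varepsilon\log(2L)<c_1-c.$$
Put
$$m=k_n+\lfloor\eta n/2\rfloor,\qquad s=t+\eta/2,\qquad d=\lfloor\varepsilon n\rfloor.$$
By (5), every polynomial $R$ of degree at most $d$ satisfies
$$|[PR]_i|\le\|R\|e^{nc}\qquad\text{for }|i-m|\le\eta n/6.\tag{7}$$
Let $J$ be the set of distinct roots of $P$ in $\{1/L\le|x|\le L\}$. For $x\in J$, put $b(x)=[P/\ell_x]_m$.

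*Step 1: localization.* We claim that every normalized $R$ of degree at most $d$ satisfies
$$\max_{x\in J}|b(x)R(x)|\ \ge\ \tfrac12\max_{x:\,(PR)(x)=0}|[PR/\ell_x]_m|\ >\ \tfrac12e^{nc_1}.\tag{8}$$
The second inequality is Corollary 8. Put $Q=PR$, and let $x$ attain the middle maximum. By (7), $x$ is not a root of $R$, so it is a root of $P$.

Since $Q(x)=0$,
$$[Q/\ell_x]_m=(1+|x|)\sum_{i>m}[Q]_ix^{i-m-1}=-(1+|x|)\sum_{i\le m}[Q]_ix^{i-m-1},\tag{9}$$
where the last expression requires $x\ne0$. Use the first sum if $|x|<1/L$ and the second if $|x|>L$. In either case, (7) and $\|Q\|\le1$ bound the result by $O(e^{nc}+L^{-\eta n/6})=O(e^{nc})$, which is impossible. Thus $x\in J$.

Now write
$$\frac{PR}{\ell_x}=R(x)\frac P{\ell_x}+(1+|x|)\,P\,\frac{R(w)-R(x)}{w-x}.$$
The last quotient has norm at most $dL^d$. By (7),
$$\big|[PR/\ell_x]_m-R(x)b(x)\big|\le(1+L)\,d\,L^de^{nc}=o(e^{nc_1}).$$
This proves (8).

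*Step 2: weighted Fekete points.* The function $b$ is nonzero at more than $d$ points of $J$. Otherwise some $R$ in (8) would vanish at all such points. Choose a $d$-element set $S\subset J$ maximizing
$$\prod_{x\in S}|b(x)|\prod_{\{x,y\}\subset S,\ x\ne y}|x-y|.$$
The maximum is positive. From now on put
$$R=\prod_{x\in S}\ell_x,\qquad R_x=R/\ell_x,\qquad Q=PR.$$
Comparing $S$ with the sets obtained by exchanging one point gives
$$|b(x)R_x(x)|=\max_{y\in J}|b(y)R_x(y)|\qquad(x\in S).$$

Pass to a subsequence with $Z_n(R)\to\nu$. Then $\nu\le\mu$, $|\nu|=\varepsilon$, and $\nu$ is supported in $\{1/L\le|x|\le L\}$. Set
$$\sigma=\mu+\nu,\qquad v=\max(V_{\sigma,s}(0),c_1).$$
Note that $\sigma(\{0\})<s<|\sigma|$. For any choice of points $x_n\in S$, apply (8) to $R_{x_n}$ and Proposition 7 to $PR_{x_n}$. This gives
$$\liminf_n\tfrac1n\log|b(x_n)R_{x_n}(x_n)|\ge v.\tag{10}$$

*Step 3: two domains.* Put $\phi(w)=U_\sigma(w)-s\log|w|$. A minimizing sequence of loops for $V_{\sigma,s}(0)$ stays in a compact subset of $\mathbb C\setminus\{0\}$. A subsequence therefore converges in the Hausdorff metric to a continuum $K$ that separates $0$ from $\infty$. Lemma 5(b), applied with the constant sequence of measures $\sigma$, shows that $\phi\le v$ on $K$.

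For $\alpha\in\{0,\infty\}$, let $\Omega_\alpha$ be the component of $\widehat{\mathbb C}\setminus K$ containing $\alpha$. These two domains are disjoint and simply connected. Let $g_\alpha$ be the Green function of $\Omega_\alpha$ with pole $\alpha$, extended by zero. On $\mathbb C\setminus\{0\}$ it is continuous and subharmonic, and $\frac1{2\pi}\Delta g_\alpha$ is the harmonic measure $\omega_\alpha$ of $\Omega_\alpha$ seen from $\alpha$.

*Step 4: upper bounds.* Define
$$F_0=\frac{R\cdot T_mP}{w^m},\qquad F_\infty=\frac{R\cdot(P-T_mP)}{w^m}.$$
We claim that, uniformly on $A'=\{1/(2L)\le|w|\le2L\}$,
$$\tfrac1n\log|F_\alpha|\le v+g_\alpha+o(1)\qquad(\alpha=0,\infty).\tag{11}$$

First, observe that
$$R\cdot T_mP-T_mQ=\sum_{l\le d}[R]_l\sum_{m-l<i\le m}[P]_i\,w^{i+l}.$$
On $A'$ this has modulus at most $d(2L)^de^{nc}|w|^m\le e^{nv}|w|^m$. So it suffices to prove (11) with $F_0,F_\infty$ replaced by
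$$G_0=T_mQ/w^m,\qquad G_\infty=(Q-T_mQ)/w^m.$$

For a positively oriented loop $\gamma$ around $0$, the residue theorem gives
$$\frac w{2\pi i}\oint_\gamma\frac{Q(\zeta)\,d\zeta}{\zeta^{m+1}(w-\zeta)}=\begin{cases}G_0(w),&w\text{ outside }\gamma,\\-G_\infty(w),&w\text{ inside }\gamma.\end{cases}$$
Fix $\kappa>0$. By upper semicontinuity, $\phi<v+\kappa$ on a neighbourhood of $K$. This neighbourhood contains the analytic loop $\gamma=\{g_\alpha=\tau\}$ when $\tau>0$ is small. Since $Z_n(Q)\to\sigma$, the integral formula and (H) give
$$|G_\alpha|\le e^{n(v+2\kappa)}\quad\text{on }\{g_\alpha\le\tau/2\}.$$
The only possible pole of $G_\alpha$ is at $\alpha$, and its order is at most $n$ because $d\le m\le n$. The maximum principle applied to $\log|G_\alpha|-ng_\alpha$ on $\{g_\alpha>\tau/2\}$ shows that
$$\tfrac1n\log|G_\alpha|\le v+2\kappa+g_\alpha$$
there as well. This proves (11).

*Step 5: Jensen's formula.* Let $a\in\operatorname{supp}\nu$, and choose $x_n\in S$ with $x_n\to a$. The function $F_\alpha/\ell_{x_n}$ is holomorphic off $0$ and vanishes on $S\setminus\{x_n\}$. By (9) applied to $P$, its modulus at $x_n$ is, for both values of $\alpha$,
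$$\frac{|x_n|}{1+|x_n|}\,|b(x_n)R_{x_n}(x_n)|.$$
By (10), this is at least $e^{n(v-o(1))}$. For $0<r<1/(2L)$, Jensen's formula and (11) give
$$\frac1n\sum_{y\in S\setminus\{x_n\}}\log^+\frac r{|y-x_n|}\le\frac1{2\pi}\int_0^{2\pi}g_\alpha(x_n+re^{i\theta})\,d\theta+o(1).$$
Truncate the kernel on the left, let $n\to\infty$, and then remove the truncation. We obtain
$$\int_0^r\nu(\overline D(a,\rho))\frac{d\rho}\rho\ \le\ \frac1{2\pi}\int_0^{2\pi}g_\alpha(a+re^{i\theta})\,d\theta\ =\ g_\alpha(a)+\int_0^r\omega_\alpha(\overline D(a,\rho))\frac{d\rho}\rho.\tag{12}$$

The left side is positive for every $r>0$, so $a\in\overline{\Omega}_0\cap\overline{\Omega}_\infty$. As the two domains are open and disjoint, $a$ lies in neither. Thus $g_0(a)=g_\infty(a)=0$.

The terms of (12) are finite, and (12) holds for all small $r$. Therefore
$$\liminf_{\rho\to0}\frac{\nu(\overline D(a,\rho))}{\omega_\alpha(\overline D(a,\rho))}\le1\qquad(a\in\operatorname{supp}\nu).$$
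By (D), $\nu\ll\omega_0$ and $\nu\ll\omega_\infty$. ∎

*Proof of Theorem 2.* Suppose there is a gap at some $z$ with $\mu(\{z\})<t$, and take $\nu,\omega_0,\omega_\infty$ from Proposition 10. The measure $\nu$ is carried by the set $E$ on which both $d\nu/d\omega_0$ and $d\nu/d\omega_\infty$ are positive. On $E$ the three measures are mutually absolutely continuous.

Removing the point $\infty$ from a domain and changing the pole do not change the null sets of harmonic measure, so (B) applies. It yields a rectifiable curve $\Gamma$ such that $\nu|_\Gamma\ne0$ and $\nu|_\Gamma\ll\mathcal H^1|_\Gamma$. Since $\nu\le\mu$, this contradicts the hypothesis on $\mu$.

Gaps can thus occur only at the finitely many atoms of mass at least $t$. Proposition 9 completes the proof. ∎

## 7. The radial case and free max-convolution

Let $\mu$ be rotationally invariant, with no moment assumption, and let $q_\mu$ be the quantile function of $|X_1|$. Write $U_\mu(w)=u(|w|)$. The function $u$ is nondecreasing and convex in $\log r$. Its subgradients with respect to $\log r$ form the interval $[\mu(|x|<r),\mu(|x|\le r)]$.

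Let $|z|=e^a$. Every loop around $z$ meets the outward radial ray from $z$, and circles centred at $z$ attain their maximum in (1) on this ray. Hence
$$V_{\mu,t}(z)=\inf_bW(a,b),\qquad W(a,b)=u(e^a+e^b)-tb.$$
The function $W$ is convex.

Let $0<y<1-t$, and suppose $r=q_\mu(y+t)>0$. At the point given by $e^a=ry/(y+t)$ and $e^b=rt/(y+t)$, the function $W$ has the subgradient $(y,0)$. So $y$ is a subgradient of $V_{\mu,t}$ with respect to $\log|z|$ at $|z|=e^a$. It follows that the radial quantile function of $\mu_t$ is
$$y\longmapsto\frac y{y+t}\,q_\mu(y+t),\qquad0<y<1-t.\tag{13}$$
This also holds when $r=0$: counting the multiplicity of the root $0$ in Theorem 1 gives $\mu_t(\{0\})\ge\mu(\{0\})-t$.

Theorem 1 therefore gives the radial formula of [HK, O, J] almost surely and without any moment condition. For the i.i.d. matrices mentioned after Corollary 3, formula (13) becomes $y/\sqrt{y+t}$.

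Finally, put $\vartheta_\mu(x)=q_\mu(x)/x$, and let $\widehat\mu_t$ be the dilation of $\mu_t/(1-t)$ by the factor $1/(1-t)$. Then (13) reads
$$\vartheta_{\widehat\mu_t}(x)=\vartheta_\mu\big(t+(1-t)x\big).$$
This is exactly how the free max-convolution power $F\mapsto(F-t)_+/(1-t)$ acts on quantile functions. If $|X_1|$ has law $\Xi(\lambda)$, then $\vartheta_\mu$ is the quantile function of $\Theta(\lambda)$. The Hasebe–Ueda homomorphism then identifies the radial law of $\widehat\mu_t$ as $\Xi(\lambda^{\boxplus1/(1-t)})$. In this sense, formula (1) extends their max-convolution description to every probability measure on the plane.
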